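\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\ve{\varepsilon}
\newcommand\vf{\varphi}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cM{\mathcal M}
\newcommand\cP{\mathcal P}
\newcommand\cR{\mathcal R}
\newcommand\cS{\mathcal S}
\newcommand\cW{\mathcal W}
\newcommand\cZ{\mathcal Z}
\newcommand\bE{\mathbb E}
\newcommand\Id{\mathbf 1}
\newcommand\cs{\mathsf c}
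\newcommand\ee{\mathbf e}
\newcommand\fe{\mathfrak e}
\newcommand\fm{\mathfrak m}
\newcommand\fN{\mathfrak N}
\newcommand\tE{\widetilde{\mathcal E}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\begin{document}
\title{Linear response for Sinai billiards with holes of positive size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finite horizon Sinai billiard with $\cC^5$ scatterers, we prove that the escape rate and the conditionally invariant measure are absolutely continuous in the size of a small hole on the boundary. Both are differentiable outside a set of sizes of Hausdorff dimension less than one, and we give formulas for the derivatives.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Response theory asks how the statistics of a chaotic system react to a small change of a parameter. The question is least understood when the system is already out of equilibrium. Ruelle settled it for smooth uniformly hyperbolic attractors \cite{Rue97}, but mechanical models have discontinuities, and for discontinuous maps differentiability may fail \cite{Bal14}. For dispersing billiards, response formulas have been obtained by expanding around the smooth invariant measure \cite{CELS93, Can26}. Away from it the reference measure is fractal, and the formal derivative involves its restriction to a curve of discontinuity. One has to show that this restriction exists and that it mixes. We do so here for billiards with a hole.

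Since \cite{PY79}, open systems have been studied by conditioning on survival. For a Sinai billiard with a small hole of size $t$, the probability of surviving $n$ collisions decays like $\lambda_t^n$. The distribution of the survivors converges to a conditionally invariant measure $\mu_t$, which is singular when $t>0$ \cite{DWY10, Dem14}. Demers and Wright \cite{DW12} proved that $\lambda_t$ and $\mu_t$ are H\"older continuous in $t$, and asked how regular escape rates can be. More is known at $t=0$. There the derivative of the escape rate has been computed for several classes of maps \cite{BY11, KL09}, and Canestrari \cite{Can26} recently proved linear response for the measures $\mu_t$ of the billiard. He leaves the case $t>0$ open, and notes that it presents further obstructions.

Other systems suggest a negative answer. For expanding circle maps, the dimension of the survivor set is a devil's staircase \cite{Urb86}. So is the escape rate of an Anosov surface map through holes bounded by stable and unstable manifolds, and it is not absolutely continuous on any interval where it is not constant \cite{DW12}.

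We show that the billiard behaves differently. For every sufficiently smooth table and every location of the hole, $\lambda_t$ and $\mu_t$ are absolutely continuous on an interval $[0,t_0]$. Linear response holds, with an explicit formula and a power saving remainder, at all sizes outside a set of Hausdorff dimension less than one. No genericity is assumed. As far as we know, H\"older continuity was the best previous result for $t>0$.

Let us explain the difficulty. Enlarging the hole kills the orbits that pass through one of its two edges and avoid it at all other times. In phase space an edge is a vertical line. On this line, survival in the past and survival in the future define two singular limiting objects, and the derivative of the escape rate is formally the mass of their product. The product makes sense if the remote past and the remote future of a particle leaving a given boundary point are nearly independent. This does not follow from mixing, because both are functions of a single angle, and it is false at a point on an axis of symmetry of the table. Moreover the map does not depend on $t$, so varying $t$ does not perturb the orbits. We prove that independence holds on average over the point (Theorem \ref{thm:independence}). The reason is geometric. Vertical lines, stable manifolds and unstable manifolds form a three-web, which cannot be straightened, even approximately, into three families of parallel lines. Grazing collisions prevent this at every scale and on every table.

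Wormell \cite{Wor22a, Wor22b} identified the mixing of slices of a fractal measure as the key to linear response for piecewise hyperbolic maps. She calls it conditional mixing, proves it for certain baker's maps and conjectures it for Lozi maps. Part (a) of Theorem \ref{thm:main} is a statement of this kind. Theorem \ref{thm:independence} is a dynamical counterpart of the trilinear estimates for curved webs in \cite{JMR95, Chr20}. In Section \ref{subsec:smoothing} we follow Christ's strategy \cite{Chr20} of reducing such an estimate to a sublevel set bound by a local Fourier decomposition. Those works concern smooth webs. Ours is only measurable, and on large sets we control slightly fewer than two derivatives of it (compare \cite{HK90, BDL18}), so its curvature is not available. The sublevel set bound is the main new ingredient. It plays the role of the non-integrability conditions of \cite{Dol98, Lec25}. The view of a nonlinear projection as a random linear projection at small scales is also found in \cite{HS12}.

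Our results have three limitations. We need $\cC^5$ scatterers, where \cite{Can26} needs $\cC^3$. The hole has to be small. Finally, we do not describe the exceptional sizes, and we make no claim about what happens at them.

Section \ref{sec:setting} contains the main theorem, and Section \ref{sec:basic} collects estimates on the billiard map. In Section \ref{sec:past-future} we state the independence of past and future. We deduce linear response from it in Section \ref{sec:response}, and we prove it in Section \ref{sec:web}. The last two sections can be read in either order.

The letters $c,C>0$ denote constants that depend only on the table, unless stated otherwise, and may change from line to line. The relation $P\sim Q$ means $cP\le Q\le CP$. We write $C_\ve$ for any quantity of the form $C\ve^{-C}$, and $|\cdot|$ for length or Lebesgue measure.

\section{Setting and results}\label{sec:setting}

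Let $\cD\subset\mathbb T^2$ be a finite union of disjoint convex scatterers, whose boundaries are $\cC^5$ and have strictly positive curvature $\kappa$. We assume that the horizon is finite, so that the free path satisfies $\tau\sim1$. The billiard map $\cF$ acts on $\cM=\partial\cD\times[-\pi/2,\pi/2]$, with the usual coordinates $x=(r,\vf)$, and preserves $d\mu_0=(2|\partial\cD|)^{-1}\cos\vf\,dr\,d\vf$. For a linear functional $\nu$ on $\cC^1(\cM)$ and a bounded function $f$, put
\[
\|\nu\|_*=\sup\{\nu(\phi):\|\phi\|_{\cC^1}\le1\},\qquad \|f\|_*=\|f\mu_0\|_*.
\]

As in \cite{Can26}, we fix $r_*\in\partial\cD$, set $r_\pm(t)=r_*\pm t|\partial\cD|/2$, and define
\[
\cH_t=[r_-(t),r_+(t)]\times\Bigl[-\frac\pi2,\frac\pi2\Bigr],\qquad \cM_t=\cM\setminus\cH_t,\qquad \cM_t^n=\bigcap_{j=0}^n\cF^{-j}\cM_t .
\]
Thus $\mu_0(\cH_t)=t$. Let $Z_n^\phi(t)=\mu_0(\phi\circ\cF^n\,\Id_{\cM_t^n})$, and let $Z_n=Z_n^1$ be the survival probability. The following is the only result on open billiards that we use.

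\begin{theorem}[\cite{Dem14}, \cite{KL99}]\label{thm:gap}
There are $\bar t,C>0$ and $\gamma\in(0,1)$ with the following property. For each $t\in[0,\bar t]$ there are $\lambda_t\in[1/2,1]$, a probability measure $\mu_t$ and a linear functional $\nu_t$, with $z_t:=\nu_t(1)\ge1/2$, such that for all $n\ge0$ and $\phi,\psi\in\cC^1(\cM)$,
\begin{equation}\label{eq:gap}
\bigl|\lambda_t^{-n}\mu_0\bigl(\psi\cdot\phi\circ\cF^n\,\Id_{\cM_t^n}\bigr)-\nu_t(\psi)\mu_t(\phi)\bigr|\le C\gamma^n\|\psi\|_{\cC^1}\|\phi\|_{\cC^1}.
\end{equation}
Moreover $\lambda_t\to1$ as $t\to0$.
\end{theorem}

This is the spectral gap of \cite[Theorem 8.1]{Dem14}, applied to $\psi\mu_0$ and tested on $\phi$. The gap is obtained there from the perturbation theorem of \cite{KL99}, which gives constants that are uniform in $t$. In particular $Z_n(t)\sim\lambda_t^n$, the escape rate is $-\log\lambda_t$, and $\mu_t(\phi)=\lim_n Z_n^\phi(t)/Z_n(t)$.

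We denote the averages over a vertical line and over the two edges of the hole by
\[
\langle f\rangle_r=\frac12\int_{-\pi/2}^{\pi/2}f(r,\vf)\cos\vf\,d\vf,\qquad \fe_t(f)=\frac{\langle f\rangle_{r_-(t)}+\langle f\rangle_{r_+(t)}}2 .
\]
Survival in the past and in the future are recorded by
\[
U_{t,k}=\prod_{j=1}^k\Id_{\cM_t}\circ\cF^{-j},\qquad V^\phi_{t,n}=\phi\circ\cF^n\prod_{j=1}^n\Id_{\cM_t}\circ\cF^{j}.
\]
Whenever the limits exist, we set
\begin{equation}\label{eq:Gamma}
\Gamma_{t,n}(\phi)=\lim_{k\to\infty}\frac{\fe_t(U_{t,k}V^\phi_{t,n})}{\lambda_t^nZ_k(t)},\qquad \Gamma_t=\lim_{n\to\infty}\Gamma_{t,n}(1).
\end{equation}
Outside the hole, $U_{t,k}/Z_k(t)$ is the density of the survivors at time $k$. So $\Gamma_{t,0}$ is the trace of $\mu_t$ on the edges, and $\Gamma_{t,n}$ is its normalized evolution. The derivatives will be
\begin{equation}\label{eq:formula}
\dot\lambda_t=-\lambda_t\Gamma_t,\qquad \dot\mu_t(\phi)=\sum_{n=0}^\infty\bigl[\mu_t(\phi)\Gamma_{t,n}(1)-\Gamma_{t,n}(\phi)\bigr].
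\end{equation}

\begin{theorem}\label{thm:main}
There are $t_0,c>0$ and a set $\fN\subset[0,t_0]$ of Hausdorff dimension at most $1-c$ such that the following hold.
\begin{itemize}
\item[(a)] For $t\in[0,t_0]\setminus\fN$ the limits \eqref{eq:Gamma} exist for all $\phi\in\cC^1(\cM)$, and there is $C_t$ with
\[
|\Gamma_{t,n}(\phi)-\Gamma_t\,\mu_t(\phi)|\le C_te^{-cn}\|\phi\|_{\cC^1}.
\]
In particular the series in \eqref{eq:formula} converges.
\item[(b)] For $t\in[0,t_0]\setminus\fN$ and $t+h\in[0,t_0]$,
\[
|\lambda_{t+h}-\lambda_t-h\dot\lambda_t|+\|\mu_{t+h}-\mu_t-h\dot\mu_t\|_*\le C_t|h|^{1+c}.
\]
\item[(c)] The function $t\mapsto|\dot\lambda_t|+\|\dot\mu_t\|_*$ is integrable on $[0,t_0]$, and for all $t,t'\in[0,t_0]$ and $\phi\in\cC^1(\cM)$,
\[
\lambda_{t'}-\lambda_t=\int_t^{t'}\dot\lambda_s\,ds,\qquad \mu_{t'}(\phi)-\mu_t(\phi)=\int_t^{t'}\dot\mu_s(\phi)\,ds.
\]
For every $p<\infty$, the same function belongs to $L^p(0,t_p)$ for some $t_p>0$.
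\end{itemize}
\end{theorem}

At $t=0$ we have $\Gamma_{0,n}(\phi)=\langle\phi\circ\cF^n\rangle_{r_*}$, and \eqref{eq:formula} becomes the formula of \cite{Can26}. By (c), the curve $t\mapsto\mu_t$ has finite length in the Wasserstein distance, and the escape rate has no singular part.

\section{Basic properties of the billiard map}\label{sec:basic}

Our reference for this section is \cite{CM06}. We write $x_j=(r_j,\vf_j)=\cF^jx$, $\cs_j=\cos\vf_j$, $\tau_j=\tau(x_j)$ and $\kappa_j=\kappa(r_j)$. The involution $\iota(r,\vf)=(r,-\vf)$ preserves $\mu_0$ and $\cH_t$, and conjugates $\cF$ to $\cF^{-1}$. Slopes are always $d\vf/dr$. The singularity set $\cS_1=\partial\cM\cup\cF^{-1}\partial\cM$ consists of $\partial\cM$ and of finitely many curves with slopes in $[-C,-c]$. Off $\cS_1$ the map is $\cC^4$, and
\begin{equation}\label{eq:DF}
D\cF=\frac{-1}{\cs_1}\begin{pmatrix}\tau\kappa+\cs_0&\tau\\ \tau\kappa\kappa_1+\kappa\cs_1+\kappa_1\cs_0&\tau\kappa_1+\cs_1\end{pmatrix},\qquad d\tau=\sin\vf_1\,dr_1-\sin\vf\,dr .
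\end{equation}
In particular $\det D\cF^j=\cs_0/\cs_j$. Put
\[
N_j=\|D\cF^j(x)\|,\qquad d_j=\operatorname{dist}(x_j,\cS_1).
\]
The four entries of $-\cs_1D\cF$ are $\sim1$. Hence, for $j\ge1$, all entries of $(-1)^jD\cF^j$ are $\sim N_j$. Together with uniform hyperbolicity, this gives, for some $\Lambda>1$,
\begin{equation}\label{eq:N}
N_{i+j}(x)\sim N_j(x)N_i(x_j),\qquad N_{j+1}\sim N_j/\cs_{j+1},\qquad N_j\ge c\Lambda^j .
\end{equation}
If $\ee$ is a unit vector in $\cC^+=[0,\infty)^2$ and $j\ge1$, then $D\cF^j\ee$ has length $\sim N_j$ and slope $\sim1$. We also have
\begin{equation}\label{eq:d}
d_0\le C\cs_0,\qquad d_0\le C\cs_1^2 .
\end{equation}
The second bound holds because $|\partial_\vf\sin\vf_1|\ge c$ and $1-|\sin\vf_1|\le\cs_1^2$. A curve with slope $\sim1$ has bounded length, and $\cS_1$ cuts it into a bounded number of pieces. The same is true of vertical lines. So there is $K>1$ such that, for all these curves $W$,
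\begin{equation}\label{eq:K}
\int_WN_j\le C|\cF^jW|\le CK^j .
\end{equation}

Let $\cW$ be the class of arcs contained in a local unstable manifold, or in a smooth component of the image of a vertical line under some $\cF^j$, $j\ge1$. These arcs have slope $\sim1$ and uniformly bounded curvature \cite[Chapter 4]{CM06}. The smooth pieces of their images are again in $\cW$.

\begin{lemma}[Growth Lemma]\label{lem:growth}
There is $\vartheta\in(0,1)$ such that the following hold for all $W\in\cW$.
\begin{itemize}
\item[(a)] Let $0\le i_1<\dots<i_k$, and let $\ve_l\in(0,1)$ satisfy $\vartheta^{i_{l+1}-i_l}\le\ve_l$ for $l<k$. Then
\[
|\{x\in W:d_{i_l}<\ve_l\text{ for all }l\}|\le\prod_{l=1}^k\bigl(C\ve_l^{2/3}\bigr).
\]
The same is true if $\cS_1$ is replaced by a vertical line in the definition of $d_i$.
\item[(b)] $|\{x\in W:N_i(x_j)>y\}|\le C(K^i/y)^{2/3}$ for all $i,j\ge0$ and $y>0$.
\end{itemize}
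\end{lemma}

\begin{proof}
We use standard families as in \cite[Section 7.4]{CM06}, without normalizing them. Such a family $\cG$ is a measure carried by short unstable curves $V$ of bounded curvature, each lying in one homogeneity strip. If $m_V$ is the mass of $V$, the density on $V$ is $\sim m_V/|V|$. Restrictions to subarcs and images under $\cF$ are again standard families. With $\cZ(\cG)=\sum_Vm_V/|V|$, the growth estimate \cite[Theorem 5.52 and Section 7.4]{CM06} reads
\[
\cZ(\cF^n\cG)\le C\bigl(\vartheta^n\cZ(\cG)+\operatorname{mass}(\cG)\bigr).
\]
The right side is at most $C\cZ(\cG)$.

Suppose first that $W$ is short and lies in one strip. Arclength on $W$ is then a family with $\cZ=1$. By transversality, the $\ve$-neighborhood of $\cS_1$, or of a vertical line, meets each $V$ inside a bounded number of arcs of length at most $C\ve$. Restricting a family $\cG$ to these arcs gives a family with $\cZ\le C\cZ(\cG)$ and mass at most $C\ve\cZ(\cG)$. After $n$ further steps, with $\vartheta^n\le\ve$, it has $\cZ\le C\ve\cZ(\cG)$. Doing this at the times $i_1,\dots,i_k$ bounds the set in (a) by $\prod_l(C\ve_l)$. Applying \eqref{eq:K} to each curve of the family at time $j$ gives $\int_WN_i(x_j)\le CK^i$, which bounds the set in (b) by $CK^i/y$.

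A general $W$ splits into such curves, whose lengths can be listed as $O(k^{-3})$, $k\ge1$. It remains to note that $\sum_k\min\{k^{-3},y\}\le Cy^{2/3}$.
\end{proof}

The scale on which $\cF^{m+1}$ is close to linear is the inverse of $\omega_m=\sum_{i=0}^mN_i/d_i$. By \eqref{eq:N} and \eqref{eq:d},
\begin{equation}\label{eq:omega}
N_i/\cs_i\le C\omega_m\qquad(0\le i\le m+1).
\end{equation}

\begin{lemma}\label{lem:ball}
If $\omega_m(x)<\infty$, then $\|D^a\cF^i(x)\|\le CN_i\omega_m^{a-1}$ for $i\le m+1$ and $1\le a\le4$. Moreover $\cF^{m+1}$ is $\cC^4$ on the ball $B(x,c/\omega_m(x))$. On this ball $d_i$ (for $i\le m$) and $\cs_i,N_i$ (for $i\le m+1$) stay within a factor $2$ of their values at $x$.
\end{lemma}

\begin{proof}
The free path is a $\cC^5$ function of $(r,r_1)$. So each differentiation of \eqref{eq:DF} costs at most a factor $C\cs_1^{-2}$, and
\begin{equation}\label{eq:DaF}
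\|D^a\cF\|\le C\cs_1^{1-2a}\qquad(a\le4).
\end{equation}
We argue by induction on $a$. For $a\ge2$ we have $D^a\cF^{j+1}=D\cF(x_j)D^a\cF^j+f_j$, where $f_j$ is a sum of terms $D^b\cF(x_j)[D^{a_1}\cF^j,\dots,D^{a_b}\cF^j]$ with $b\ge2$ and $\sum a_l=a$. Each of them is bounded by
\[
C\cs_{j+1}^{1-2b}N_j^b\omega_m^{a-b}\le CN_{j+1}(N_j/d_j)^{b-1}\omega_m^{a-b}\le CN_{j+1}\frac{N_j}{d_j}\,\omega_m^{a-2}.
\]
Multiplying by $\|D\cF^{i-j-1}(x_{j+1})\|\sim N_i/N_{j+1}$ and summing over $j<i$ proves the first claim.

Now follow a segment of length $\delta/\omega_m(x)$ from $x$. As long as the listed quantities stay within a factor $2$, the point $x_i$ moves by at most $C\delta N_i/\omega_m$, and $D\cF^i$ by at most $C\delta N_i$. By the definition of $\omega_m$ and \eqref{eq:omega}, for small $\delta$ they then stay within a factor $3/2$. The second claim follows by continuity.
\end{proof}

\section{Past and future observables}\label{sec:past-future}

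Let $W^s_\ve(x)$ be the part of the local stable manifold of $x$ within arclength $\ve$ of $x$.

\begin{definition}
Let $H\ge1$. A Borel function $v$ with $|v|\le H$ is an $H$-\emph{future observable} if, for every $\ve>0$ and all $x$ outside a set of $\mu_0$-measure at most $H\ve$,
\[
|v(y)-v(x)|\le H\ve\quad\text{for all }y\in W^s_\ve(x).
\]
We call $u$ an $H$-\emph{past observable} if $u\circ\iota$ is an $H$-future observable.
\end{definition}

Nothing is required across the stable manifolds. The next theorem, proved in Section \ref{sec:web}, is the core of the paper.

\begin{theorem}\label{thm:independence}
There is $c>0$, and for each $H$ there is $C_H$, such that for every $H$-past observable $u$ and every $H$-future observable $v$,
\[
\int_{\partial\cD}|\langle uv\rangle_r|\,dr\le C_H\min\{\|u\|_*,\|v\|_*\}^c .
\]
\end{theorem}

\begin{remark}
The bound cannot hold for each $r$. Suppose that the table is symmetric about the normal line at a point $\bar r$. Let $\phi\ne0$ be smooth, symmetric and of zero mean, and take $v=\phi\circ\cF^n$ and $u=v\circ\iota$. Then $\|v\|_*\to0$ as $n\to\infty$. However $u=v$ on the line $r=\bar r$, so that $\langle uv\rangle_{\bar r}\to\mu_0(\phi^2)>0$.
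\end{remark}

The functions of Section \ref{sec:setting} fit this framework.

\begin{lemma}\label{lem:UV}
For $t\le\bar t$, $n\ge0$ and $\|\phi\|_{\cC^1}\le1$, the function $V^\phi_{t,n}$ is a $C$-future observable, $U_{t,n}$ is a $C$-past observable, and
\[
\|V_{t,n}^{\phi-\mu_t(\phi)}\|_*+\|U_{t,n+1}-\lambda_tU_{t,n}\|_*\le C\gamma^{n/2}.
\]
\end{lemma}

\begin{proof}
Since $U_{t,n}=V^1_{t,n}\circ\iota$, it is enough to consider $V$. If $y\in W^s_\ve(x)$, then $|x_j-y_j|\le C\Lambda^{-j}\ve$. The set of $x$ such that some $x_j$ is within $C\Lambda^{-j}\ve$ of an edge has measure at most $C\ve$. For the other $x$, the function $V^\phi_{t,n}$ varies by at most $C\ve$ on $W^s_\ve(x)$.

For $n\ge1$, the functions $V_{t,n}^{\phi-\mu_t(\phi)}$ and $V^1_{t,n+1}-\lambda_tV^1_{t,n}$ have the form $f\circ\cF$, where $f$ is respectively
\[
(\phi-\mu_t(\phi))\circ\cF^{n-1}\,\Id_{\cM_t^{n-1}}\quad\text{and}\quad\Id_{\cM_t^n}-\lambda_t\Id_{\cM_t^{n-1}}.
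\]
In both cases $|f|\le2$, and $\|f\|_*\le C\gamma^n$ by \eqref{eq:gap}. Let $\|\psi\|_{\cC^1}\le1$. Cutting off $\psi\circ\cF^{-1}$ at distance $\delta$ from $\iota\cS_1$ gives a function of $\cC^1$ norm at most $C/\delta$, by \eqref{eq:d}. Hence $|\mu_0(\psi\cdot f\circ\cF)|\le C\delta+C\gamma^n/\delta$, and we take $\delta=\gamma^{n/2}$.
\end{proof}

\section{Linear response}\label{sec:response}

We now deduce Theorem \ref{thm:main} from Theorem \ref{thm:independence}. In this section $\|\phi\|_{\cC^1}\le1$ and $t,t'\in[0,\bar t]$. We first differentiate at finite time.

\begin{lemma}\label{lem:finite}
$\displaystyle Z_m^\phi(t')-Z_m^\phi(t)=-\int_t^{t'}\sum_{k+n=m}\fe_s(U_{s,k}V^\phi_{s,n})\,ds$.
\end{lemma}

\begin{proof}
Let $t<t'$, and let $\mathsf t(x)=\inf\{s\le\bar t:x\in\cH_s\}$, with $\inf\emptyset=\infty$. For $i\ne j$ the set $\{\mathsf t(x_i)=\mathsf t(x_j)<\infty\}$ is null, because $r_j$ is piecewise strictly monotone along the lines $r_i=\mathrm{const}$. So for almost every $x\in\cM_t^m\setminus\cM_{t'}^m$, the minimum $s$ of $\mathsf t(x_0),\dots,\mathsf t(x_m)$ is attained at a single time $k$, and $s\in(t,t']$. The time $k$ is characterized by $U_{s,k}V^1_{s,m-k}(x_k)=1$ with $s=\mathsf t(x_k)$. For each $k$ we change variables from $x$ to $x_k$, and use that $\mu_0=\int_t^{t'}\fe_s\,ds$ on $\cH_{t'}\setminus\cH_t$.
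\end{proof}

We approximate $\mu_t$ and $\lambda_t$ by $\mu_{t,m}(\phi)=Z_m^\phi(t)/Z_m(t)$ and $\lambda_{t,m}=Z_{m+1}(t)/Z_m(t)$. By \eqref{eq:gap}, the errors are $O(\gamma^m)$.

\begin{lemma}\label{lem:continuity}
Let $m\ge1$, $k,n\le m$ and $f_t=U_{t,k}V^\phi_{t,n}$. Then
\begin{itemize}
\item[(a)] $|\lambda_t-\lambda_{t'}|+\|\mu_t-\mu_{t'}\|_*\le C|t-t'|^c$;
\item[(b)] $|\langle f_t\rangle_r-\langle f_{t'}\rangle_r|\le Cm|t-t'|^{2/3}$;
\item[(c)] $|\langle f_t\rangle_r-\langle f_t\rangle_{r'}|\le C^m|r-r'|^{1/3}$ for $r,r'$ on the same scatterer.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:finite}, $\mu_{t,m}$ and $\lambda_{t,m}$ are Lipschitz in $t$ with constant $C^m$. Optimizing over $m$ gives (a).

The image of a vertical line consists of a bounded number of curves in $\cW$, and $\cF$ does not contract it by more than a constant. By Lemma \ref{lem:growth}(a) and time reversal, for each $j\ne0$ the angles for which $x_j\in\cH_t\triangle\cH_{t'}$ have measure at most $C|t-t'|^{2/3}$. This gives (b).

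For (c), call $x=(r,\vf)$ good if both $x$ and $\iota x$ satisfy the following: $d_j\ge\ve$ and $N_j\le K^m/\ve$ for $0\le j\le m$, and $x_j$ is at distance at least $\ve$ from the edges for $1\le j\le m$. By Lemma \ref{lem:growth}(a), \eqref{eq:K} and the transversality of $\cS_1$ to the vertical, the other angles have measure at most $Cm\ve^{2/3}$. For good $x$ we have $\omega_m\le(m+1)K^m\ve^{-2}$. Choose $\ve$ so that $|r-r'|=c\ve^2/((m+1)K^m)$. By Lemma \ref{lem:ball}, the orbits of $x$ and $(r',\vf)$ stay at distance less than $\ve$ for $|j|\le m$. So the values of $f_t$ at these two points differ by at most $C\ve$, and (c) follows.
\end{proof}

In particular $Z_m^\phi$ is $\cC^1$ in $t$, and the derivatives $\partial_t\mu_{t,m}$ and $\partial_t\log\lambda_{t,m}$ are $1/3$-H\"older with constant $C^m$. All the errors below are controlled by
\[
\cE_n(t)=\max_{k\le n+1}\ \sup_{\|\phi\|_{\cC^1}\le1}\Bigl\{\bigl|\fe_t\bigl(U_{t,k}V_{t,n}^{\phi-\mu_t(\phi)}\bigr)\bigr|+\bigl|\fe_t\bigl((U_{t,n+1}-\lambda_tU_{t,n})V_{t,k}^\phi\bigr)\bigr|\Bigr\}.
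\]
Clearly $\cE_n\le C$, and Lemma \ref{lem:continuity} gives
\begin{equation}\label{eq:E-holder}
|\cE_n(t)-\cE_n(t')|\le C^{n+1}|t-t'|^c .
\end{equation}

\begin{proposition}\label{prop:E}
There is $\eta>0$ such that $\int_0^{\bar t}\cE_n(t)\,dt\le Ce^{-4\eta n}$.
\end{proposition}

\begin{proof}
Divide $[0,\bar t]$ into intervals $I$ of length $\sim\delta$, and pick $t_I\in I$. For $t\in I$, replace $t$ by $t_I$ in $U$, $V$, $\lambda_t$ and $\mu_t$, but not in $\fe_t$. By Lemma \ref{lem:continuity}(a),(b), this changes $\cE_n(t)$ by at most $C(n+1)\delta^c$.

Next take a partition of unity $\{\phi_a\}$ on $\cM$ with $O(\delta^{-2})$ elements, of $\cC^1$ norm $O(\delta^{-1})$, supported in $\delta$-balls around points $y_a$. Replacing $\phi$ by $\sum_a\phi(y_a)\phi_a$ costs $C\delta$. By linearity, what remains is bounded on $I$ by a sum of $O((n+1)\delta^{-2})$ terms $C\delta^{-1}|\langle uv\rangle_{r_\pm(t)}|$, where $u$ and $v$ do not depend on $t$. By Lemma \ref{lem:UV}, they are $C$-past and $C$-future observables, and one of them has $\|\cdot\|_*$ norm at most $C\gamma^{n/2}$. Since $r_\pm$ is affine in $t$, Theorem \ref{thm:independence} yields
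\[
\int_0^{\bar t}\cE_n\,dt\le C(n+1)\bigl(\delta^c+\delta^{-4}\gamma^{cn}\bigr).
\]
We conclude by taking $\delta=\gamma^{cn/5}$.
\end{proof}

Set $\tE_n(t)=\lambda_t^{-2n}\cE_n(t)$ and
\[
\Delta_m(t)=(m+1)\Bigl(\frac\gamma{\lambda_t}\Bigr)^m+\sum_{i\ge m/2}(i+1)\tE_i(t).
\]

\begin{lemma}\label{lem:convergence}
If $\Delta_0(t)<\infty$, then the limits \eqref{eq:Gamma} exist, and
\begin{gather*}
|\Gamma_{t,n}(\phi)-\Gamma_t\mu_t(\phi)|\le C\sum_{i\ge n}\tE_i(t),\qquad|\dot\lambda_t|+\|\dot\mu_t\|_*\le C\Delta_0(t),\\
\|\partial_t\mu_{t,m}-\dot\mu_t\|_*+|\partial_t\log\lambda_{t,m}+\Gamma_t|\le C\Delta_m(t).
\end{gather*}
\end{lemma}

\begin{proof}
We drop $t$ from the notation. Let $s_{k,n}(\phi)=\lambda^{-k-n}\fe(U_kV_n^\phi)$ and $\tilde\phi=\phi-\mu_t(\phi)$. By the definition of $\cE_n$,
\begin{equation}\label{eq:s}
|s_{k+1,n}(\phi)-s_{k,n}(\phi)|\le C\tE_k\quad(n\le k+1),\qquad|s_{k,n}(\tilde\phi)|\le C\tE_n\quad(k\le n).
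\end{equation}
Hence $s_{\infty,n}=\lim_ks_{k,n}$ exists. It equals $z_t\Gamma_{t,n}$, because $Z_k/\lambda^k\to z_t$. Moreover
\begin{equation}\label{eq:s2}
|s_{k,n}(\tilde\phi)|\le C\sum_{i\ge n}\tE_i\qquad(0\le k\le\infty).
\end{equation}
By time reversal, $s_{k,n}(1)=s_{n,k}(1)$. So we can apply \eqref{eq:s} in both indices, and we find that $\Gamma_t$ exists and
\begin{equation}\label{eq:s3}
|s_{k,n}(1)-z_t\Gamma_t|\le C\sum_{i\ge\min\{k,n\}}\tE_i .
\end{equation}
Since $s_{0,0}(1)=1$ and $\dot\mu_t(\phi)=-z_t^{-1}\sum_ns_{\infty,n}(\tilde\phi)$, the first two claims follow.

Lemma \ref{lem:finite}, \eqref{eq:gap} and the trivial bound $|s_{k,n}(\phi)|\le\lambda^{-k-n}$ give
\[
\partial_t\mu_{t,m}(\phi)=-\frac{\lambda^m}{Z_m}\sum_{k+n=m}s_{k,n}\bigl(\phi-\mu_{t,m}(\phi)\bigr)=-\frac1{z_t}\sum_{k+n=m}s_{k,n}(\tilde\phi)+O\bigl((m+1)(\gamma/\lambda)^m\bigr).
\]
We compare the last sum with $\sum_ns_{\infty,n}(\tilde\phi)$, using \eqref{eq:s} for $n\le m/2$ and \eqref{eq:s2} for $n>m/2$. The difference is $O(\Delta_m)$. In the same way,
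\[
\partial_t\log\lambda_{t,m}=-\frac1{z_t}\Bigl(\sum_{k+n=m+1}s_{k,n}(1)-\sum_{k+n=m}s_{k,n}(1)\Bigr)+O\bigl((m+1)(\gamma/\lambda)^m\bigr).
\]
Match the term $(k,n)$ of the second sum with $(k+1,n)$ if $k\ge n$, and with $(k,n+1)$ otherwise. By \eqref{eq:s}, the matched terms contribute $O(\Delta_m)$. Exactly one term of the first sum is left over, and both of its indices are at least $m/2$. By \eqref{eq:s3} it equals $z_t\Gamma_t+O(\Delta_m)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $t_0$ so that $\lambda_t^{-2}\le\min\{e^\eta,\gamma^{-1}\}$ on $[0,t_0]$. By Proposition \ref{prop:E}, $\Delta_0\in L^1(0,t_0)$ and $\Delta_m\to0$ in $L^1(0,t_0)$. Thus $\mu_{t,m}(\phi)$ and $\log\lambda_{t,m}$ converge uniformly, and by Lemma \ref{lem:convergence} their derivatives converge in $L^1$. This proves the integral formulas in (c). Since $\cE_n\le C$, we also have $\|\cE_n\|_{L^p}\le Ce^{-4\eta n/p}$. So $\Delta_0\in L^p(0,t_p)$ as soon as $\lambda_t^{-2}\le e^{\eta/p}$ on $[0,t_p]$.

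Extend $\cE_n$ to an even function of period $2\bar t$, and let $\cE_n^*$ be its centered Hardy--Littlewood maximal function. It also satisfies \eqref{eq:E-holder}. Put
\[
\fN_n=\{t\in[0,t_0]:\cE_n^*(t)>e^{-2\eta n}\},\qquad\fN=\limsup_{n\to\infty}\fN_n.
\]
Fix a large constant $A$. For large $n$, every interval of length $e^{-An}$ that meets $\fN_n$ lies in $\{\cE_n^*>e^{-2\eta n}/2\}$. By the maximal inequality, this set has measure at most $Ce^{-2\eta n}$ in a period. Hence $\fN_n$ is covered by $Ce^{(A-2\eta)n}$ intervals of length $e^{-An}$, and $\fN$ has Hausdorff dimension at most $1-2\eta/A$.

If $t\notin\fN$, then $\cE_n(t)\le\cE_n^*(t)\le C_te^{-2\eta n}$ for all $n$, and Lemma \ref{lem:convergence} gives (a). Moreover $\Delta_m(t)$, and the average of $\Delta_m$ between $t$ and $t+h$, are at most $C_te^{-cm}$. Inserting $\partial_t\mu_{t,m}$ in the formula of (c), we get
\[
\|\mu_{t+h}-\mu_t-h\dot\mu_t\|_*\le\Bigl|\int_t^{t+h}\|\dot\mu_s-\dot\mu_t\|_*\,ds\Bigr|\le|h|\bigl(C_te^{-cm}+C^m|h|^{1/3}\bigr).
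\]
We take for $m$ a small multiple of $\log|h|^{-1}$. The same argument applies to $\log\lambda_t$, and (b) follows.
\end{proof}

\section{The billiard web}\label{sec:web}

This section proves Theorem \ref{thm:independence}. It concerns only the closed billiard. We fix
\[
\sigma=\min\{\tfrac1{100}\log\Lambda,\ \log\vartheta^{-1}\},\qquad\theta=0.96,
\]
and define the compact sets
\[
\cP_\ve=\{x:d_i\ge\ve e^{-\sigma i}\text{ for all }i\ge0\}.
\]
By invariance, $\mu_0(\cM\setminus\cP_\ve)\le C\ve$. By Lemma \ref{lem:growth}, the set $\cP=\bigcup_{\ve>0}\cP_\ve$ has full length in every $W\in\cW$.

\subsection{The stable slope}
\textit{We write the slope of the stable direction as a series, and show that it has almost two derivatives on $\cP_\ve$.}

For $m\ge1$, let $p_m=-\partial_rr_m/\partial_\vf r_m$ be the slope of the level curves of $r_m$. The Jacobian of $(r_m,r_{m+1})$ is $-\cs_0\tau_m/(\cs_m\cs_{m+1})$, by \eqref{eq:DF}. Therefore $p_m=-\kappa+\cs_0g_m$, where
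\[
g_m=\sum_{i=0}^{m-1}q_i,\qquad q_0=-\frac1\tau,\qquad q_i=\frac{\tau_i}{\cs_i\cs_{i+1}|\partial_\vf r_i\,\partial_\vf r_{i+1}|}\quad(i\ge1).
\]
The matrix $D\cF^j$ sends the slope $p_{j+m}(x)$ to $p_m(x_j)$. Solving for $p_{j+m}$ gives, for $j,m\ge1$,
\begin{equation}\label{eq:cocycle}
g_{j+m}-g_j=\frac1{\cs_j(\partial_\vf r_j)^2\bigl(\mathsf s_j+\kappa_j-\cs_jg_m(x_j)\bigr)},\qquad\mathsf s_j=\frac{\partial_\vf\vf_j}{\partial_\vf r_j}\sim1 .
\end{equation}
For $j=1$ this is the mirror equation
\begin{equation}\label{eq:mirror}
-\frac1{g_{m+1}}=\tau+\frac{\cs_1}{2\kappa_1-\cs_1g_m(x_1)} .
\end{equation}
It shows by induction that $-g_m\sim1$, and hence $-p_m\sim1$.

By Lemma \ref{lem:ball} and \eqref{eq:omega}, each factor $f$ in the formula for $q_m$ satisfies $\|D^af\|\le C|f|\omega_m^a$ for $a\le3$. With the convention $N_{-1}=1$, we obtain
\begin{equation}\label{eq:q}
\|D^aq_m\|\le C|q_m|\omega_m^a\quad(a\le3),\qquad|q_m|\sim\frac1{N_{m-1}N_m}\le\frac C{d_mN_m^2}.
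\end{equation}
Suppose that $d_i\ge\ve e^{-\sigma|i-j|}$ for some $j\ge0$ and all $i\le m$. Since $N_i\le C\Lambda^{i-m}N_m$, it follows that
\begin{equation}\label{eq:tempered}
\omega_m\le C\Upsilon N_m,\qquad|q_m|\le C\Upsilon N_m^{-2},\qquad\text{where }\Upsilon=\ve^{-1}e^{\sigma|m-j|}.
\end{equation}
The case $j=0$ shows that the series
\[
g:=\sum_{m\ge0}q_m,\qquad\nabla g=(\partial_rg,\partial_\vf g):=\sum_{m\ge0}\nabla q_m
\]
converge uniformly on each $\cP_\ve$. We put $p=-\kappa+\cs_0g$ and $\nabla p=\lim\nabla p_m$. The next lemma justifies the notation.

\begin{lemma}\label{lem:whitney}
For $x,x'\in\cP_\ve$ at distance $\delta$ in a coordinate chart,
\[
|g(x')-g(x)-\nabla g(x)(x'-x)|+\delta|\nabla g(x')-\nabla g(x)|\le C\ve^{-3}\delta^{1+\theta}.
\]
\end{lemma}

\begin{proof}
Consider the same expression with $q_m$ in place of $g$. If $\delta\omega_m\le c$ at one of the two points, then Lemma \ref{lem:ball} and Taylor's formula bound it by the value of $C|q_m|(\delta\omega_m)^2$ at that point. Otherwise we bound each term separately by \eqref{eq:q}. In both cases it is at most $C\delta^{1+\theta}$ times the larger of the values of $|q_m|\omega_m^{1+\theta}$ at $x$ and $x'$. By \eqref{eq:tempered} these values are at most $C\ve^{-3}e^{3\sigma m}\Lambda^{-(1-\theta)m}$, which is summable.
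\end{proof}

\begin{lemma}\label{lem:renormalization}
\begin{itemize}
\item[(a)] For $W\in\cW$ and $y>0$, $|\{x\in W:|\nabla g(x)|>y\}|\le Cy^{-2/3}$.
\item[(b)] Let $x\in\cP$, $j\ge1$, and let $\ee\in\cC^+$ be a unit vector. There are a unit vector $\ee'\in\cC^+$ and a number $h$ with $|h|\sim1$ such that
\[
\nabla g(x)\,\ee=\nabla g_j(x)\,\ee+\frac h{N_j}\nabla g(x_j)\,\ee'+O\Bigl(\frac{\omega_{j-1}}{\cs_jN_j^2}\Bigr).
\]
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:q}, $|\nabla q_m|\le C\Lambda^{-m}\sum_{i\le m}d_i^{-1}$, so $|\nabla g|\le C\sum_i\Lambda^{-i}d_i^{-1}$. If this exceeds $y$, then $d_i<C\Lambda^{-i/2}/y$ for some $i$. Now Lemma \ref{lem:growth}(a) gives (a).

For (b), differentiate \eqref{eq:cocycle} along $\ee$ and let $m\to\infty$. The last factor in the denominator is $\sim1$. The derivative of $g_m(x_j)$ produces the middle term, with $\ee'$ parallel to $D\cF^j\ee$. The functions $\cs_j$, $\partial_\vf r_j$, $\mathsf s_j$ and $\kappa_j$ have logarithmic derivatives $O(\omega_{j-1})$, and they produce the error term.
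\end{proof}

\subsection{Regularity along stable manifolds}
\textit{We show that $\partial_\vf p$ gains derivatives when it is restricted to a stable manifold.}

\begin{lemma}\label{lem:leaves}
For $x=(r_0,\vf_0)\in\cP_{2\ve}$, the equation $\Phi'=p(r,\Phi)$, $\Phi(r_0)=\vf_0$, has a solution on $|r-r_0|\le c\ve$ whose graph lies in $\cP_\ve$ and in the local stable manifold of $x$. The function $r\mapsto\partial_\vf p(r,\Phi(r))$ has $\cC^{1,1}$ norm at most $C_\ve$.
\end{lemma}

\begin{proof}
Fix $m\ge1$. Let $z(r)$ be the level curve of $r_m$ through $x$, parametrized by $r$. Put $z_i=\cF^iz$ and $\ell_i=|z_i'|$. The vector $z_m'$ is vertical, so by time reversal $\ell_i\le C\Lambda^{j-i}\ell_j$ for $j\le i\le m$. Also $\ell_0\sim1$. Hence $|z_i-x_i|\le\ve e^{-\sigma i}$ as long as $|r-r_0|\le c\ve$. The curve can therefore be continued over this interval, and it satisfies $d_i\ge\ve e^{-\sigma i}$ for $i\le m$.

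We claim that
\begin{equation}\label{eq:leaf}
|z_i^{(a)}|\le C_\ve\ell_i\qquad(1\le a\le4,\ 0\le i\le m).
\end{equation}
Let $a\ge2$, and assume this for lower orders. Then $z_{i+1}^{(a)}=D\cF(z_i)z_i^{(a)}+f_i$, where $f_i$ is at least quadratic in the lower derivatives. By \eqref{eq:DaF} and \eqref{eq:d}, $|f_i|\le C_\ve e^{4\sigma i}\ell_i^2$. We split vectors at $z_i$ along the two invariant directions $z_i'$ and $D\cF^i(z)(0,1)$, which are uniformly transverse. The vectors $z_0^{(a)}$ and $z_m^{(a)}$ are vertical. So the first component of $z_i^{(a)}$ vanishes at $i=0$, and the second vanishes at $i=m$. Solving forward for the first and backward for the second, we get
\[
|z_i^{(a)}|\le C\sum_{j<i}|f_j|\frac{\ell_i}{\ell_{j+1}}+C\sum_{i\le j<m}|f_j| .
\]
By \eqref{eq:DF} and time reversal, $\ell_{j+1}\ge c\,\cs_j\ell_j\ge c\ve e^{-\sigma j}\ell_j$. Hence both sums are at most $C_\ve\ell_i\sum_je^{5\sigma j}\Lambda^{-j}$. This proves \eqref{eq:leaf}.

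Differentiating $\partial_rr_m+p_m\partial_\vf r_m=0$ in $\vf$ shows that $\partial_\vf p_m=-\frac d{dr}\log|\partial_\vf r_m|$ along $z$. Also $\ell_m|\partial_\vf r_m|=\det D\cF^m=\cs_0/\cs_m$. Therefore
\[
\partial_\vf p_m(z(r))=\frac d{dr}\bigl(\log\ell_m+\log\cs_m-\log\cs_0\bigr).
\]
We have $\ell_m=|\vf_m'|$ and $\ell_m/\cs_m\le C/\ve$. So by \eqref{eq:leaf} this function has $\cC^2$ norm at most $C_\ve$.

Finally let $m\to\infty$, along a subsequence for which the curves converge. The limit curve lies in $\cP_\ve$ and its images shrink exponentially, so it lies in a stable manifold. By \eqref{eq:tempered}, the series defining $p_m$ and $\partial_\vf p_m$ on the $m$-th curve have uniformly small tails. So these functions converge to $p$ and $\partial_\vf p$ on the limit curve, and the lemma follows.
\end{proof}

\subsection{Grazing collisions}
\textit{We show that $\nabla g$ takes large values on a definite part of every long unstable curve.}

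For $x\in\cP$, let $\fm(x)=\min\{|\nabla g(x)\,\ee|:\ee\in\cC^+,\ |\ee|=1\}$.

\begin{lemma}\label{lem:kick}
For all $\ell,Y>0$ there is $\delta>0$ such that $|\{x\in W:\fm(x)>Y\}|\ge\delta$ for every $W\in\cW$ with $|W|\ge\ell$.
\end{lemma}

\begin{proof}
We start with one collision. Let a dot denote the derivative along a unit vector of $\cC^+$. By \eqref{eq:DF},
\[
|\dot r_1|\sim\cs_1^{-1},\qquad\dot\tau=\sin\vf_1\,\dot r_1+O(1),\qquad\dot\cs_1=-\kappa_1\sin\vf_1\,\dot r_1+O(1).
\]
Differentiating \eqref{eq:mirror} and letting $m\to\infty$, we find
\[
\dot g/g^2=\bigl(1-\tfrac12\bigr)\sin\vf_1\,\dot r_1+O\bigl(1+\cs_1|\nabla g(x_1)|\bigr).
\]
Hence, when $\cs_1\le1/2$,
\begin{equation}\label{eq:kick}
\fm(x)\ge c/\cs_1-C-C\cs_1|\nabla g(x_1)| .
\end{equation}

Suppose that the lemma fails along a sequence $W_k$ of arcs of length $\ell$. Their curvatures are bounded, so we may assume that they converge in $\cC^1$ to an open arc $W_\infty$ of slope $\sim1$. The images of $W_\infty$ grow exponentially, but connected curves of slope $\sim1$ have bounded length. So there is a first $j\ge0$ such that $z_j\in\cS_1$ for some $z\in W_\infty$. The map $\cF^j$ is smooth near $z$. The point $z_j$ is not in $\partial\cM$, because it is interior to a curve of positive slope. So the trajectory from $z_j$ first meets a scatterer tangentially. The curve $\cF^jW_\infty$ crosses the corresponding singularity curve transversally. Therefore $\cF^{j+1}$ is smooth along $W_\infty$ on one side of $z$, and there $\cs_{j+1}$ is positive and tends to $0$ at $z$.

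From now on constants may depend on $z$ and $j$, but not on $k$ or on the small number $\rho$. For all large $k$, the curve $W_k$ contains an arc $V$ close to $z$ on which $\cF^{j+1}$ is smooth and $\cs_{j+1}$ ranges over $[\rho,2\rho]$. Then $\cF^{j+1}V\in\cW$ has length $\sim\rho$, and $N_{j+1}\sim\rho^{-1}$ on $V$. By Lemma \ref{lem:renormalization}(a), $|\nabla g|\le C\rho^{-3/2}$ on half of $\cF^{j+1}V$. The corresponding subset of $V$ has length at least $c\rho^2$. On it, by Lemma \ref{lem:renormalization}(b) and \eqref{eq:kick},
\[
\fm(x)\ge c\,\fm(x_j)-C\ge c\rho^{-1}-C\rho^{-1/2}.
\]
For small $\rho$ this exceeds $Y$, which is a contradiction.
\end{proof}

\subsection{Non-concentration}
\textit{We use the previous lemma at many scales to show that, along an unstable curve, $\partial_\vf g$ is rarely close to a smooth function.}

Given an integer $b\ge1$, we say that the time $j$ is \emph{$b$-regular} for $x$ if
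\[
d_i\ge e^{-\sigma\max\{b,|i-j|\}}\quad\text{for all }i\ge0.
\]
Let $\cR_b\subset\cP_{e^{-\sigma b}}$ be the set of points for which $0$ is $b$-regular. If $j$ is $b$-regular for $x$, then $x_j\in\cR_b$. By Lemma \ref{lem:growth}(a), $|W\setminus\cR_b|\to0$ as $b\to\infty$, uniformly in $W\in\cW$.

\begin{lemma}\label{lem:regular}
Let $\zeta>0$. For all large $b$ there are $c,C>0$ such that the following holds for all $W\in\cW$ and $T\ge1$. The set of $x\in W$ for which at least $\zeta T$ times $j\le T$ are not $b$-regular has length at most $Ce^{-cT}$.
\end{lemma}

\begin{proof}
Each such time lies in an interval $[i-a,i+a]$ with $i\ge0$, $a\ge b$ and $d_i<e^{-\sigma a}$. By the Vitali covering lemma we can select disjoint intervals of this kind, with parameters $(i_l,a_l)$, that meet $[0,T]$ and satisfy $\sum a_l\ge\zeta T/9$. Since $i_{l+1}-i_l\ge a_l$, Lemma \ref{lem:growth}(a) shows that a given selection occurs on a set of length at most
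\[
\prod_l\bigl(Ce^{-2\sigma a_l/3}\bigr)\le e^{-\sigma\zeta T/27}\prod_l\bigl(Ce^{-\sigma a_l/3}\bigr).
\]
The sum of the last product over all selections is at most
\[
\prod_{i\ge0}\Bigl(1+\sum_{a\ge\max\{b,i-T\}}Ce^{-\sigma a/3}\Bigr)\le C\exp\bigl(CTe^{-\sigma b/3}\bigr).
\]
This proves the lemma when $b$ is large.
\end{proof}

\begin{proposition}\label{prop:nonconcentration}
Let $W\in\cW$ be parametrized as $x(r)$, $r\in I_W$. Let $L\ge1$, and let $f:I_W\to\mathbb R$ satisfy $|f'(r)-f'(r')|\le L|r-r'|^{1/2}$. Then the set
\[
E=\{r\in I_W:|\partial_\vf g(x(r))-f(r)|\le L^{-3}\}
\]
has measure at most $CL^{-c}$.
\end{proposition}

\begin{proof}
Let $2^{n-1}<L\le2^n$. We may assume that $n$ is large. We call a set negligible if its measure is at most $Ce^{-cn}$. We only consider dyadic intervals $J$ with $2^{-3n}\le|J|\le2^{-2n}$. Discarding a negligible set, we may assume that $I_W$ is a union of dyadic intervals of length $2^{-2n}$. Fix $T\sim n$ such that $N_j\le2^{4n}$ implies $j\le T$.

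\smallskip\noindent\emph{Step 1: most points have many regular scales.}
Define $\zeta$ by $K^\zeta=2^{1/10}$, and let $i_*=\lceil\zeta n\rceil$. By Lemma \ref{lem:growth}(b), outside a negligible set we have $N_{i_*}(x_j)\le2^{0.7n}$ for all $j\le T$. Consider the $i_*$ consecutive times starting from the first $j$ with $N_j\ge2^{2.1n}$. By \eqref{eq:N}, they all satisfy $c2^{2.1n}\le N_j\le C2^{2.8n}$. By Lemma \ref{lem:regular} we can fix $b_0$ such that, outside a negligible set, at least half of them are $b_0$-regular. From now on constants may depend on $b_0$.

If $j$ is $b_0$-regular for $x$, then $\omega_j\le CN_j$ by \eqref{eq:tempered}. So we can fix $\delta_0>0$ such that the arc $\{x(r'):|r'-r|\le\delta_0/N_j\}$ around $x=x(r)$ lies in the ball of Lemma \ref{lem:ball} with $m=j$. Call $J$ \emph{active} if there are $r\in J$ and a $b_0$-regular time $j\ge1$ for $x(r)$ with
\[
\delta_0/2<|J|\,N_j(x(r))\le\delta_0 .
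\]
For each active $J$ fix one such time $j(J)\le T$. By \eqref{eq:N}, for a given point only a bounded number of times correspond to the same $J$. Hence there is $\zeta'>0$ such that all points outside a negligible set belong to at least $\zeta'n$ active intervals. Conversely $N_{j(J)}\sim|J|^{-1}$ on all of $J$. So, among the active intervals containing a given point, only a bounded number share the same $j(J)$.

\smallskip\noindent\emph{Step 2: an active interval contains a definite set that is incompatible with $E$.}
Let $J$ be active and $j=j(J)$. Write $y(r)=\cF^jx(r)$. Then $y(J)\in\cW$ has length $\sim1$, and $|y'|\sim|J|^{-1}$. By \eqref{eq:q}, \eqref{eq:tempered} and the curvature bound, the second derivative of $r\mapsto\partial_\vf g_j(x(r))$ on $J$ is at most
\[
C\sum_{m<j}|q_m|\omega_m^3\le C\sum_{m<j}e^{4\sigma(j-m)}N_m\le CN_j\le C|J|^{-1}.
\]
So this function is affine on $J$ up to an error $O(|J|)$. The same is true of $f$, because $L|J|^{3/2}\le|J|$. Also $L^{-3}\le8|J|$. By Lemma \ref{lem:renormalization}(b) with $\ee=(0,1)$, there is an affine function $P$ such that
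\[
\bigl|h(r)\nabla g(y(r))\,\ee'(r)-P(r)\bigr|\le C\qquad(r\in E\cap J),
\]
where $|h(r)|\sim1$ and $\ee'(r)\in\cC^+$ is a unit vector. Consequently
\begin{equation}\label{eq:on-E}
|\nabla g(y(r))|\ge c|P(r)|-C,\qquad\fm(y(r))\le C(|P(r)|+1)\qquad(r\in E\cap J).
\end{equation}
By Lemma \ref{lem:renormalization}(a), there is $Y_0$ such that $|\nabla g\circ y|\le Y_0$ on $J$, except on a set of measure $|J|/8$. Let $Y_1$ be a large constant. There are two cases.
\begin{itemize}
\item If $\max_J|P|\ge Y_1$, then $|P|\ge Y_1/2$ on the first or the last quarter $J'$ of $J$. By \eqref{eq:on-E}, $|\nabla g\circ y|\ge Y_0+1$ on $E\cap J'$. We put $J^*=\{r\in J':|\nabla g(y(r))|\le Y_0\}$.
\item If $\max_J|P|<Y_1$, let $J'=J$. By \eqref{eq:on-E}, $\fm\circ y\le Y_2$ on $E\cap J$, for a constant $Y_2$. We put $J^*=\{r\in J:\fm(y(r))\ge Y_2+1\}$.
\end{itemize}
Using Lemma \ref{lem:kick} in the second case, we find $\varpi>0$ such that in both cases $|J^*|\ge2\varpi|J|$ and
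\begin{equation}\label{eq:separation}
|\nabla g(y(r))-\nabla g(y(r'))|\ge1\qquad(r\in E\cap J',\ r'\in J^*).
\end{equation}

\smallskip\noindent\emph{Step 3: reduction to finite depth.}
Let $b$ be so large that $|\{r\in J:y(r)\notin\cR_b\}|\le\varpi|J|$ for all active $J$. It will be fixed at the end; note that $\varpi$ and $\zeta'$ do not depend on it. By Lemma \ref{lem:whitney}, $\nabla g$ is uniformly continuous on $\cR_b$. So there is $k_1=k_1(b)\ge2$ such that the left side of \eqref{eq:separation} is less than $1$ whenever $y(r),y(r')\in\cR_b$ and $|r-r'|\le2^{-k_1}|J|$.

Let $\hat J\subset J'$ be the union of the dyadic intervals of length $2^{-k_1}|J|$ that meet $J^*\cap y^{-1}(\cR_b)$. Then $|\hat J|\ge\varpi|J|$. By \eqref{eq:separation}, if $r\in E\cap\hat J$ then $y(r)\notin\cR_b$. In particular, $j(J)$ is not $b$-regular for $x(r)$.

\smallskip\noindent\emph{Step 4: counting.}
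For $2n\le k\le3n$, define $X_k=\Id_{\hat J}-|\hat J|/|J|$ on each active interval $J$ of length $2^{-k}$, and $X_k=0$ elsewhere. The function $X_k$ has mean zero on dyadic intervals of length $2^{-k}$, and is constant on those of length $2^{-k-k_1}$. Along each residue class of $k$ modulo $k_1$ we thus have bounded martingale differences. By Azuma's inequality, $\sum_kX_k\ge-\varpi\zeta'n/2$ outside a negligible set.

Together with Step 1, this shows that all points outside a negligible set lie in at least $\varpi\zeta'n/2$ of the sets $\hat J$. If such a point is in $E$, then by Steps 3 and 1 it has at least $\zeta''T$ times $j\le T$ that are not $b$-regular. Here $\zeta''>0$ does not depend on $b$. We now fix $b$ so large that Lemma \ref{lem:regular} applies with $\zeta''$. Then $E$ is negligible.
\end{proof}

\subsection{The web is not flat}
\textit{We introduce local product coordinates, and turn Proposition \ref{prop:nonconcentration} into a sublevel set bound.}

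Let $\ve$ be small. Divide $\cM$ into coordinate rectangles $Q$ with sides $\sim\ve^4$, and let $I_Q$ be the $r$-projection of $Q$. Call $Q$ \emph{good} if it meets $\cP_{2\ve}\cap\iota\cP_{2\ve}$. The other rectangles have total measure at most $C\ve$.

Fix a good $Q$, and let $\hat Q$ be its dilation by a large constant factor. On $\hat Q$ we have $\cos\vf\ge c\ve$. By Lemma \ref{lem:whitney} and Whitney's extension theorem \cite[Chapter VI]{Ste70}, there is a function $\tilde g$, of $\cC^{1,\theta}$ norm at most $C\ve^{-3}$, whose value and gradient on $\cP_\ve\cap\hat Q$ are $g$ and $\nabla g$. Let $p^s=-\kappa+\cos\vf\,\tilde g$. The same construction on $\iota\hat Q$, reflected by $\iota$, gives a slope field $p^u$. Since $\hat Q$ has diameter $O(\ve^4)$, we have $-p^s\sim p^u\sim1$ on it.

Let $\Phi^s(r,\beta)$ and $\Phi^u(r,\alpha)$ solve $\partial_r\Phi^s=p^s(r,\Phi^s)$ and $\partial_r\Phi^u=p^u(r,\Phi^u)$, with values $\beta$ and $\alpha$ at the midpoint of $I_Q$. We call their graphs leaves, and we regard $\alpha$ and $\beta$ as functions on $\hat Q$. They have $\cC^{1,\theta}$ norms at most $C_\ve$. The functions $a^s=\log\partial_\beta\Phi^s$ and $a^u=\log\partial_\alpha\Phi^u$ vanish at the midpoint of $I_Q$, and
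\begin{equation}\label{eq:a}
\partial_ra^s=\partial_\vf p^s(r,\Phi^s),\qquad\partial_ra^u=\partial_\vf p^u(r,\Phi^u).
\end{equation}
In particular $a^s,a^u=O(\ve)$.

Choose intervals $A\supset\alpha(Q)$ and $B\supset\beta(Q)$ of length $O(\ve^4)$. For $(\alpha,\beta)\in A\times B$, the two leaves meet at one point, whose abscissa $R(\alpha,\beta)$ lies in a fixed interval $\hat I\supset I_Q$ of length $\sim\ve^4$. We take the dilation factor so large that all these leaves stay in $\hat Q$ over $\hat I$. Implicit differentiation gives
\[
\partial_\alpha R=-\frac{e^{a^u}}{p^u-p^s},\qquad\partial_\beta R=\frac{e^{a^s}}{p^u-p^s}.
\]
The web would be flat if the function
\[
G(\alpha,\beta)=\log|\partial_\alpha R/\partial_\beta R|=a^u(R,\alpha)-a^s(R,\beta)
\]
were the sum of a function of $\alpha$ and a function of $\beta$. Note that $G$ is $\theta$-H\"older with constant $C_\ve$.

Let $\cB$ be the set of $\beta\in B$ whose leaf meets $\cP_{2\ve}$ over $I_Q$. Define $\cA\subset A$ in the same way, with $\iota\cP_{2\ve}$. By Lemma \ref{lem:leaves} and uniqueness of solutions, the leaves labelled by $\cB$ are, over $\hat I$, pieces of stable manifolds contained in $\cP_\ve$. Those labelled by $\cA$ belong to $\cW$, and along them $\partial_\vf p^u$ has $\cC^{1,1}$ norm at most $C_\ve$.

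\begin{lemma}\label{lem:sublevel}
For all measurable real functions $f_1,f_2$ and all $\delta\in(0,1)$, the set
\[
\Omega=\{(\alpha,\beta)\in\cA\times\cB:|G(\alpha,\beta)-f_1(\alpha)-f_2(\beta)|\le\delta\}
\]
has measure at most $C_\ve\delta^c$.
\end{lemma}

\begin{proof}
Let $\Omega_\alpha=\{\beta:(\alpha,\beta)\in\Omega\}$. Dividing $A$ into intervals of length $\delta^{1/4}$ and using Cauchy--Schwarz, we get
\[
|\Omega|^2\le C\delta^{-1/4}\iint_{|\alpha-\alpha'|\le\delta^{1/4}}|\Omega_\alpha\cap\Omega_{\alpha'}|\,d\alpha\,d\alpha'.
\]
The pairs with $|\alpha-\alpha'|\le\delta^{1/2}$ contribute at most $C\delta^{1/4}$. So it is enough to prove that $|\Omega_\alpha\cap\Omega_{\alpha'}|\le C_\ve|h|^c$ when $\alpha,\alpha'\in\cA$ and $h=\alpha'-\alpha$ satisfies $h^2\ge\delta$. We may assume that $|h|$ is smaller than any given power of $\ve$, and that the intersection is not empty.

Put $D(r)=a^u(r,\alpha')-a^u(r,\alpha)-f_1(\alpha')+f_1(\alpha)$. Take $\beta\in\Omega_\alpha\cap\Omega_{\alpha'}$, and let $r=R(\alpha,\beta)$, $r'=R(\alpha',\beta)$ and $x=(r,\Phi^u(r,\alpha))\in\cP_\ve$. Subtracting the two inequalities that define $\Omega$ eliminates $f_2$, and gives
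\[
D(r)+\bigl[a^u(r',\alpha')-a^u(r,\alpha')\bigr]-\bigl[a^s(r',\beta)-a^s(r,\beta)\bigr]=O(h^2).
\]
We expand the brackets by \eqref{eq:a}, and use $r'-r=h\,\partial_\alpha R+O(C_\ve|h|^{1+\theta})$. The result is
\begin{equation}\label{eq:expansion}
D(r)+h\,e^{a^u(r,\alpha)}\,\frac{\partial_\vf p^s-\partial_\vf p^u}{p^u-p^s}(x)=O(C_\ve|h|^{1+\theta}).
\end{equation}
At $x$ we have $\partial_\vf p^s=\cos\vf\,\partial_\vf g-\sin\vf\,\tilde g$. Hence
\begin{equation}\label{eq:close}
|\partial_\vf g(x)-f(r)|\le C_\ve|h|^\theta,\qquad f=\frac1{\cos\vf}\Bigl(\sin\vf\,\tilde g+\partial_\vf p^u-(p^u-p^s)\,e^{-a^u}\frac Dh\Bigr).
\end{equation}
Here everything is evaluated along the leaf $\alpha$, so $f$ is a function on $\hat I$ that does not depend on $\beta$.

It remains to bound the regularity of $f$. By \eqref{eq:a}, $D'$ is the difference between the values of $\partial_\vf p^u$ on the two leaves. So $\|D'\|_\infty\le C_\ve|h|^\theta$ and $\|D'\|_{\cC^{1,1}}\le C_\ve$. By interpolation, $\|D'\|_{\cC^{1/2}}\le C_\ve|h|^{3\theta/4}$. By \eqref{eq:expansion}, $|D|\le C_\ve|h|$ at one point. Thus $\|D/h\|_{\cC^{1,1/2}}\le C_\ve|h|^{-0.28}$. All the other functions in the formula for $f$ have $\cC^{1,1/2}$ norm at most $C_\ve$ along the leaf.

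Let $L=|h|^{-0.3}$. Since $|h|$ is small, $\|f\|_{\cC^{1,1/2}}\le L$, and the error in \eqref{eq:close} is at most $|h|^{0.9}=L^{-3}$. By Proposition \ref{prop:nonconcentration}, the possible values of $r$ have measure at most $C|h|^c$. Since $\partial_\beta R\sim1$, the same is true of $\beta$.
\end{proof}

\subsection{Smoothing}\label{subsec:smoothing}
\textit{We show that fast oscillations in $\beta$ cannot be cancelled by a function of $\alpha$ times a function of $r$, and we prove Theorem \ref{thm:independence}.}

Let $\bE_k$ denote averaging over the dyadic intervals of length $2^{-k}$.

\begin{lemma}\label{lem:trilinear}
Let $w,\bar u,\bar v$ be measurable real functions of one variable, bounded by $1$. Suppose that $\bar u$ vanishes outside $\cA$ and $\bar v$ vanishes outside $\cB$. Then $v_k=\bE_{k+1}\bar v-\bE_k\bar v$ satisfies
\[
\Bigl|\int_Qw(r)\,\bar u(\alpha)\,v_k(\beta)\,dr\,d\alpha\Bigr|\le C_\ve2^{-ck}.
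\]
\end{lemma}

\begin{proof}
Put $X=2^{\lfloor k/10\rfloor}$ and $s=X^32^{-k}$. We may assume that $s$ is much smaller than $\ve^4$. For dyadic intervals $I,J$ of length $s$, let $u_I=\bar u\Id_I$ and $v_J=v_k\Id_J$. Since $v_J$ is an orthogonal projection of $\bar v\Id_J$,
\begin{equation}\label{eq:L2}
\|u_I\|_2^2\le|\cA\cap I|,\qquad\|v_J\|_2^2\le|\cB\cap J|.
\end{equation}
The cells $\{\alpha\in I,\beta\in J\}$ have diameter $O(s)$, and those that meet $\partial Q$ contribute $O(s)$. We sum over the $O(s^{-2})$ cells contained in $Q$.

\smallskip\noindent\emph{Linearization.}
In the coordinates $(r,\alpha)$ we have $\partial_\alpha\beta=e^G$ and $\partial_r\beta\sim1$. So, near a cell,
\[
\beta=\beta_{IJ}+\rho_{IJ}\,\alpha+\rho'_{IJ}\,r+O(C_\ve s^{1+\theta}),
\]
where $\rho_{IJ},\rho'_{IJ}\sim1$, and $\log\rho_{IJ}$ is a value of $G$ on $I\times J$. The contribution of the cell is an integral over $\alpha\in I$ and over $r$ in an interval of length $O(s)$. The step function $v_J$ has $O(X^3)$ jumps. So replacing $\beta$ by the affine function changes this integral by at most $C_\ve X^3s^{2+\theta}$. The total error is at most $C_\ve X^3s^\theta\le C_\ve2^{-k/3}$.

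By Cauchy--Schwarz in $r$ and Plancherel's theorem, the linearized integral is at most $C(sS_{IJ})^{1/2}$, where
\[
S_{IJ}=\int|\hat u_I(\rho_{IJ}\xi)|^2\,|\hat v_J(\xi)|^2\,d\xi .
\]
By Cauchy--Schwarz over the cells, the sum of these bounds is at most $C(s^{-1}\sum S_{IJ})^{1/2}$. It is therefore enough to prove that
\begin{equation}\label{eq:goal}
s^{-1}\sum S_{IJ}\le C_\ve X^{-c}.
\end{equation}

\smallskip\noindent\emph{Resonances.}
Write $u_I$ as its product with a smooth bump function at scale $s$. Taking Fourier transforms and using Cauchy--Schwarz gives
\[
|\hat u_I(\xi)|^2\le Cs\int|\hat u_I(\xi')|^2(1+s|\xi-\xi'|)^{-2}\,d\xi'.
\]
We omit the intervals for which $u_I$ or $v_J$ vanishes. Choose independent random frequencies $\xi'_I$ and $\xi_J$, with densities proportional to $|\hat u_I|^2$ and $|\hat v_J|^2$. By \eqref{eq:L2}, the left side of \eqref{eq:goal} is at most $C$ times the expectation of
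\[
\sum|\cA\cap I|\,|\cB\cap J|\,\bigl(1+s|\xi'_I-\rho_{IJ}\xi_J|\bigr)^{-2}.
\]
We distinguish three kinds of terms.

The function $v_J$ has mean zero on dyadic intervals of length $2^{-k}$. So it is the derivative of a function of $L^2$ norm at most $2^{-k}\|v_J\|_2$. Hence the event $s|\xi_J|\le X^2$ has probability at most $(X^22^{-k}/s)^2=X^{-2}$, and these terms contribute $O(X^{-2})$. The terms with $s|\xi'_I-\rho_{IJ}\xi_J|\ge X$ also contribute $O(X^{-2})$.

For the remaining terms, $\xi'_I/(\rho_{IJ}\xi_J)=1+O(X^{-1})$. Since $s^\theta\le CX^{-1}$, we get
\[
\bigl|G-\log|\xi'_I|+\log|\xi_J|\bigr|\le C_\ve X^{-1}\quad\text{on }I\times J.
\]
For each realization of the frequencies, apply Lemma \ref{lem:sublevel} with $f_1=\log|\xi'_I|$ on $I$ and $f_2=-\log|\xi_J|$ on $J$. It bounds the total weight of these terms by $C_\ve X^{-c}$. This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:independence}]
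In this proof $C$ may depend on $H$, but exponents do not. By time reversal it is enough to prove the bound with $\|v\|_*$. We may assume that $|u|,|v|\le1$. By duality, we have to bound $\mu_0(wuv)$ for functions $w=w(r)$ with $|w|\le1$.

Let $\ve$ be small and $2^{-k_0}\le\ve^4$. For each good $Q$, take $B$ to be a union of dyadic intervals of length $2^{-k_0}$. By \eqref{eq:a} and the bound $\cos\vf\ge c\ve$, there is a constant $m_Q\le C$ such that, on the leaves labelled by $A$ and by $B$ respectively,
\begin{equation}\label{eq:density}
d\mu_0=m_Q(1+O(\ve))\,dr\,d\alpha,\qquad d\mu_0=m_Q(1+O(\ve))\,dr\,d\beta .
\end{equation}
Define
\[
v_Q(\beta)=\frac{\Id_\cB(\beta)}{|I_Q|}\int_{I_Q}v(r,\Phi^s(r,\beta))\,dr,
\]
and define $u_Q(\alpha)$ in the same way. If $x\in Q\cap\cP_{2\ve}$, then $\beta(x)\in\cB$, and the leaf of $x$ over $I_Q$ lies in $W^s_\ve(x)$. Since $v$ is a future observable, $|v(x)-v_Q(\beta(x))|\le H\ve$ outside a set of total measure at most $C\ve$. The same holds for $u$. Hence
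\[
\mu_0(wuv)=\sum_{Q\text{ good}}m_Q\int_Qw(r)\,u_Q(\alpha)\,v_Q(\beta)\,dr\,d\alpha+O(\ve).
\]
We expand $v_Q=\bE_{k_0}v_Q+\sum_{k\ge k_0}(\bE_{k+1}v_Q-\bE_kv_Q)$, with convergence in $L^1$. By Lemma \ref{lem:trilinear}, the series contributes at most $C_\ve2^{-ck_0}$ after summing over $Q$.

The term $\bE_{k_0}v_Q$ contributes at most $C\sum_Q\sum_Jm_Q|I_Q|\,|\int_Jv_Q|$, where $J$ runs over the dyadic intervals of length $2^{-k_0}$ in $B$. Let $Q_J=\{r\in I_Q,\ \beta\in J\}\subset\hat Q$. By \eqref{eq:density},
\[
m_Q|I_Q|\int_Jv_Q=\int_{Q_J}v\,d\mu_0+O\bigl(\ve\mu_0(Q_J)+\mu_0(Q_J\setminus\cP_{2\ve})\bigr).
\]
The rectangles $\hat Q$ have bounded overlap, so the error terms add up to $O(\ve)$. The boundary of $Q_J$ consists of four short curves. Smoothing its indicator function at scale $\|v\|_*^{1/2}$ gives $|\int_{Q_J}v\,d\mu_0|\le C\|v\|_*^{1/2}$. There are $O(\ve^{-4}2^{k_0})$ pairs $(Q,J)$. Altogether,
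\[
|\mu_0(wuv)|\le C\ve+C_\ve2^{-ck_0}+C\ve^{-4}2^{k_0}\|v\|_*^{1/2}.
\]
We take $2^{k_0}$ to be a large fixed power of $\ve^{-1}$, so that the second term is $O(\ve)$. Then we take $\ve$ to be a small power of $\|v\|_*$. This proves the theorem.
\end{proof}

\end{document}
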